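\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,lmodern,enumitem}
\usepackage[a4paper,margin=0.9in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}\newcommand{\Hb}{\mathbb H}
\renewcommand{\P}{\mathbb P}\newcommand{\E}{\mathbb E}\newcommand{\Q}{\mathbb Q}
\newcommand{\Lc}{\mathcal L}\newcommand{\Cc}{\mathcal C}
\newcommand{\Mc}{\mathcal M}\newcommand{\Sc}{\mathcal S}
\newcommand{\eps}{\varepsilon}\newcommand{\one}{\mathbf 1}
\renewcommand{\d}{\mathrm d}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\mm}{\mathsf m}\newcommand{\cc}{\mathsf c}
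\newcommand{\sh}{\mathsf s}\newcommand{\ee}{\mathsf e}

\title{An isomorphism theorem for subcritical Brownian loop soups\\ and the measurability of their level lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Lc_D^\theta$ be a planar Brownian loop soup with intensity $\theta\in(0,1/2]$. Jego, Lupu and Qian built a conformally invariant field $h_\theta$ from its clusters and showed that CLE$_\kappa$ and SLE$_\kappa$, $\kappa=\kappa(\theta)\in(8/3,4]$, can be coupled with $h_\theta$ as level lines. They conjectured that the occupation field of the soup is a multiple of the renormalised power $|h_\theta|^{1/(1-\theta)}$, and left open whether $h_\theta$ determines its level lines.

We prove the conjecture, which extends Le Jan's isomorphism to every subcritical intensity. We then prove that the occupation field determines the closures of all the clusters, and does so locally. It follows that $h_\theta$ carries exactly the information of the occupation field and of one fair sign per cluster, and that its CLE$_\kappa$ and SLE$_\kappa$ level lines are measurable functions of it. This extends the theorem of Schramm and Sheffield from $\kappa=4$ to all $\kappa\in(8/3,4]$. We also show that $h_\theta$ is not Gaussian when $\theta<1/2$.
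\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Brownian loop soup $\Lc_D^\theta$ of Lawler and Werner \cite{LW04} is a Poisson point process of loops in a planar domain $D$, with intensity $\theta$ times the Brownian loop measure. For $\theta\le1/2$ its loops form infinitely many clusters. The outer boundaries of the outermost ones form a conformal loop ensemble CLE$_\kappa$ \cite{SW12}, where $\kappa\in(8/3,4]$ is given by
\begin{equation}\label{E:kappa}
2\theta=(6-\kappa)(3\kappa-8)/(2\kappa).
\end{equation}
At $\theta=1/2$, the Gaussian free field (GFF) ties the geometry of the soup to its occupation field:
\begin{itemize}[leftmargin=*]
\item the GFF is the sum of the Minkowski contents of the clusters, with independent signs \cite{ALS23};
\item half its Wick square is the centred occupation field $\wick L$ \cite{LJ11};
\item its level lines are SLE$_4$ and CLE$_4$ curves, and both the level lines and the closed clusters are functions of the field \cite{SS13,Dub09,ALS23}.
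\end{itemize}

Jego, Lupu and Qian \cite{JLQ23} extended the first statement to $\theta<1/2$. Each cluster $\Cc$ has a Minkowski content $\mu_\Cc$, and with i.i.d.\ symmetric signs $\sigma_\Cc$ the sum
\begin{equation}\label{E:h}
h_\theta=\sum_\Cc\sigma_\Cc\,\mu_\Cc
\end{equation}
is a conformally invariant random distribution. It has a constant height gap across the CLE$_\kappa$ loops. This construction goes from the soup to the field, and the present paper is about the way back:
\begin{center}
\emph{What does $h_\theta$ know about the loop soup when $\theta<1/2$?}
\end{center}
It is conjectured in \cite[Figure 1.1]{JLQ23} that $\wick L$ is a constant times the renormalised $|h_\theta|^{1/(1-\theta)}$. Whether $\wick L$ and the CLE are measurable with respect to $h_\theta$ is left open in the introduction of that paper. The known proofs at $\theta=1/2$ rest on Gaussian calculus and on the theory of local sets, and neither is available for $h_\theta$. We settle both questions and identify the $\sigma$-algebra generated by $h_\theta$.

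\subsection{The occupation field as a power of \texorpdfstring{$h_\theta$}{h theta}}

Throughout, $D\subset\C$ is bounded and simply connected. Let $h_{\theta,\eps}(x)$ be the average of $h_\theta$ over the disc $D(x,\eps)$.

\begin{theorem}[Isomorphism]\label{T:iso}
Let $\theta\in(0,1/2]$. There is a constant $c_\theta\in(0,\infty)$, depending only on $\theta$, such that for every continuous $f$ with compact support in $D$,
\begin{equation}\label{E:iso}
\int_Df(x)\Big(|h_{\theta,\eps}(x)|^{\frac1{1-\theta}}-\E\big[|h_{\theta,\eps}(x)|^{\frac1{1-\theta}}\big]\Big)\d x\ \xrightarrow[\eps\to0]{L^1}\ c_\theta\,(\wick L,f).
\end{equation}
Moreover, for each $x\in D$, $h_{\theta,\eps}(x)/|\log\eps|^{1-\theta}$ converges in law to $\sigma\,(c_\theta\Gamma_\theta/2\pi)^{1-\theta}$, where $\Gamma_\theta$ is a Gamma$(\theta)$ variable and $\sigma$ is an independent symmetric sign. In particular, $h_\theta$ is not Gaussian when $\theta<1/2$.
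\end{theorem}

The renormalisation in \eqref{E:iso} is purely additive, as for the Wick square. The last assertion confirms a prediction of \cite{JLQ23}.

\subsection{Recovering the clusters and the level lines}

By a \emph{polygon} we mean a simply connected domain $V$ with $\overline V\subset D$ which is a component of the interior of a finite union of closed dyadic squares. There are countably many polygons. Set
\begin{equation}\label{E:Vstar}
V^*:=V\setminus\bigcup_{\Cc\not\subset V}\overline\Cc .
\end{equation}
All $\sigma$-algebras are completed.

\begin{theorem}[The occupation field determines the clusters]\label{T:clusters}
Let $\theta\in(0,1/2]$. For every polygon $V$, the set $V^*$ is measurable with respect to the restriction of $\wick L$ to $V$. The collection $\{\overline\Cc\}$ of closed clusters is measurable with respect to $\wick L$.
\end{theorem}

By exploring part of a CLE loop and mapping the unexplored domain to $\Hb$, \cite[Theorem 1.8]{JLQ23} defines a field $h_\theta^{\rm mixed}$ with wired boundary conditions on $\R^-$ and zero boundary conditions on $\R^+$. It is coupled with a level line $\eta$, which is a chordal SLE$_\kappa$.

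\begin{theorem}[The field determines its level lines]\label{T:level}
Let $\theta\in(0,1/2]$ and let $\kappa$ be given by \eqref{E:kappa}.
\begin{enumerate}
\item The occupation field, the closed clusters, their signs and the CLE$_\kappa$ are measurable with respect to $h_\theta$. Each set $V^*$ is measurable with respect to the restriction of $h_\theta$ to $V$.
\item The measures $\mu_\Cc$ are measurable with respect to $\wick L$. Given $\wick L$, the only randomness left in $h_\theta$ is that of the signs in \eqref{E:h}, which are i.i.d.\ and symmetric.
\item The SLE$_\kappa$ curve $\eta$ is measurable with respect to $h_\theta^{\rm mixed}$.
\end{enumerate}
\end{theorem}

\subsection{Relation to earlier work}

On a metric graph, the clusters are the components of the set where the occupation field is positive, and Lupu's isomorphism \cite{Lup16} is the analogue of Theorem \ref{T:level}(2) at $\theta=1/2$. In the continuum, $\wick L$ is a centred distribution and has no zero set to read. Lehmkuehler, Qian and Werner \cite{LQW24} showed that information is indeed lost: at $\theta=1/2$, $\wick L$ does not determine the union of the loops. The closures in Theorem \ref{T:clusters} therefore cannot be dropped in general. In the opposite direction, Lupu \cite{Lup25} expresses the Wick powers of the GFF through its clusters.

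For $\kappa\ne4$, SLE$_\kappa$ is known to be a function of the GFF in the flow line coupling \cite{Dub09,MS16}. There the values of the field along the curve contain a winding term, whereas in Theorem \ref{T:level} they are constant on each side.

We use the crossing exponent of \cite{JLQ25}. It has recently been sharpened to an up-to-constants estimate \cite{Eng26,CG26}. We do not use these refinements: \eqref{E:iso} requires exact asymptotics for a related quantity, which we prove in Section \ref{S:Phi}.

\subsection{Organisation of the paper}

\begin{itemize}[leftmargin=*]
\item Section \ref{S:prelim} states the results that we take from the literature.
\item Section \ref{S:Phi} shows that the renormalised probability of connecting a point to a circle of radius $e^{-s}$ is asymptotic to a multiple of $s^{1-\theta}$.
\item Section \ref{S:iso} proves Theorem \ref{T:iso}. Near a point, the soup is governed by a single Gamma variable $\ell$, and $|h_{\theta,\eps}|$ concentrates around a multiple of $\ell^{1-\theta}$. Two such variables are so weakly correlated that this leading order is enough, as in non-central limit theorems \cite{DM79}.
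\item Section \ref{S:GFF} is about the GFF. We show that observing an even functional of a zero-boundary field erases the effect of any boundary condition on the conditional mean of the field.
\item Section \ref{S:meas} proves Theorems \ref{T:clusters} and \ref{T:level}. The critical case of Theorem \ref{T:clusters} is an intermediate step and follows from Section \ref{S:GFF}. For $\theta<1/2$ we add an independent soup of intensity $1/2-\theta$. The original connections are exactly those present with conditional probability one after this addition.
\end{itemize}

\section{Preliminaries}\label{S:prelim}

We follow the normalisations of \cite{JLQ23}. Brownian motion has generator $\Delta$ and Green function $G_D$. We write $g_D=2\pi G_D$, so that $g_D(x,y)\sim-\log|x-y|$. The field $\wick L$ is the compensated sum of the occupation measures of the loops, and has covariance $\theta G_D^2$ \cite{LJ11}. We freely use the FKG inequality for Poisson processes. Constants $c,C$ may change from line to line.

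\subsection{Clusters and the field \texorpdfstring{$h_\theta$}{h theta}}

Let $\theta\in(0,1/2]$. The closures of the clusters are pairwise disjoint compact subsets of $D$, and only finitely many have diameter above a given threshold. For a polygon $V$, the set $V^*$ is open and its components are simply connected. Given the clusters not contained in $V$, the other loops form independent soups in these components. We call this the \emph{Markov property}. See \cite{SW12,QW19} for these facts.

Call $e^{-s}\partial\D$ the circle of \emph{level} $s$. For $0\le s<T$, let $Z(s,T)$ be the probability that a cluster of $\Lc_\D^\theta$ meets levels $s$ and $T$. Set $Z(s,T)=1$ for $s\ge T$, $Z(T)=Z(1,T)$ and $Z_r=Z(|\log r|)$. By \cite[Theorem 1.2]{JLQ25} and \cite[Theorem 3.1]{JLQ23} respectively,
\begin{equation}\label{E:known}
Z(T)=T^{-(1-\theta)+o(1)},\qquad\text{and}\qquad\Phi(s):=\lim_{T\to\infty}\frac{Z(s,T)}{Z(T)}\ \text{ exists.}
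\end{equation}
The function $\Phi$ is nondecreasing, with $\Phi(0)=0$ and $\Phi(1)=1$.

\begin{theorem}[{\cite[Theorems 1.3, 1.4, 1.9 and 1.10]{JLQ23}}]\label{T:JLQ}
For each cluster, $Z_r^{-1}\one_{\{\mathrm{dist}(x,\Cc)<r\}}\d x$ converges weakly in probability as $r\to0$ to a nonzero finite measure $\mu_\Cc$ on $\overline\Cc$. The series \eqref{E:h} converges a.s.\ and in $L^2$ in $H^{-s}(\C)$ for every $s>0$. The covariance of $h_\theta$ is $|\log|x-y||^{2(1-\theta)+o(1)}$ near the diagonal, away from $\partial D$. When $\theta=1/2$, there is a GFF $h$ with covariance $g_D$ such that $h_{1/2}$ and $\wick L$ are positive multiples of $h$ and $\wick{h^2}$.
\end{theorem}

Since $\mu_\Cc\in H^{-s}$ for all $s>0$, it does not charge circles. When $\theta=1/2$, its support is the whole of $\overline\Cc$ \cite[Theorems 1 and 2]{ALS23}.

\subsection{Estimates on the loop measure}

A \emph{circuit} in an annulus is a loop of the soup which is contained in the annulus and separates its two boundary circles. By scaling and independence, a circuit between levels $s$ and $s+b$ exists with probability at least $1-e^{-cb}$, for $b\ge1$. By \cite[Lemma 2.6]{JLQ23}, for $s,w\ge1$,
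\begin{equation}\label{E:loopcross}
\mu_\D^{\rm loop}(\text{loops meeting levels $s$ and $s+w$})=(1+O(e^{-w}))\log(1+s/w).
\end{equation}

We also recall the standard decomposition of loops into crossings. Let $A$ be a finite union of disjoint closed discs in $D$ and let $A'$ be a closed set disjoint from $A$. A \emph{crossing} of a loop starts at the first visit to $A$ after a visit to $A'$, and ends at the next visit to $A'$. Under the loop measure restricted to loops meeting both sets, the unordered family of crossings is distributed according to
\begin{equation}\label{E:decomp}
\sum_{n\ge1}\frac1n\prod_{k\in\Z/n\Z}\d z_k\;\P_{z_k}(\d e_k)\;\mathfrak h\big(\mathrm{end}(e_k),z_{k+1}\big).
\end{equation}
Here $\d z$ is the uniform probability measure on each circle of $\partial A$, and $\P_z$ is the law of Brownian motion stopped on $A'$, restricted to paths that stay in $D$. The function $\mathfrak h(w,\cdot)$ is the hitting density of $A$ for Brownian motion started at $w$ and killed on $\partial D$.

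Suppose that one disc of $A$, dilated by $e^\Lambda$ with $\Lambda$ large, stays in $D$, avoids the other discs and does not have $w$ in its interior. Then on the boundary of that disc, $\mathfrak h(w,\cdot)$ is constant up to a factor $1+O(\Lambda e^{-\Lambda})$. This follows from the Fourier expansion of the Poisson kernel of an annulus.

\section{Asymptotics of the renormalised connection probability}\label{S:Phi}

The goal of this section is the following result.

\begin{proposition}\label{P:Phi}
There is $b_\theta\in(0,\infty)$ such that $\Phi(s)\sim b_\theta s^{1-\theta}$ as $s\to\infty$.
\end{proposition}

We begin with three consequences of FKG. Let $K\subset\overline\D$ be a union of paths, each meeting $\partial\D$. Its \emph{depth} is $-\log\mathrm{dist}(0,K\cup\partial\D)$; depth in any other disc is defined by scaling. Write $K\leftrightarrow T$ if $K$ reaches level $T$, or if a cluster of $\Lc_\D^\theta$ meets both $K$ and level $T$.

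\begin{lemma}\label{L:FKG}
For $\beta>1-\theta$, $s\ge0$, $T\ge2$, $b\ge1$ and $K$ of depth $w$,
\begin{gather}
Z(s,T)\le C_\beta(1+s)^\beta Z(T),\label{E:dom}\\
Z(T+s)/Z(T)\to1\quad\text{as }T\to\infty,\label{E:slow}\\
(1-e^{-cb})\,Z((w-b)_+,T)\le\P(K\leftrightarrow T)\le Z(w,T).\label{E:depth}
\end{gather}
\end{lemma}

\begin{proof}
For $1\le s\le T-1$, a circuit between levels $s$ and $s+1$ glues two crossing clusters, so $Z(T)\ge cZ(s+1)Z(s,T)$. With \eqref{E:known} this gives \eqref{E:dom}. The case $s\le1$ follows from monotonicity, and the case $s\ge T-1$ from \eqref{E:known}.

For \eqref{E:slow}, extend a crossing cluster using a circuit between levels $T-\sqrt T$ and $T$, and a loop meeting levels $T-\sqrt T$ and $T+s$. Both exist with probability tending to one.

The upper bound in \eqref{E:depth} is clear. For the lower bound we may assume $b<w<T$. A circuit between levels $w-b$ and $w$ then meets both $K$ and any cluster going from level $w-b$ to level $T$.
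\end{proof}

\begin{proof}[Proof of Proposition \ref{P:Phi}]
\textbf{Step 1: a renewal inequality.}
For $s>1$, let $W_s$ be the depth in $e^{-s}\D$ of the loops that are not contained in this disc. Let $X$ have distribution function $(x/(1+x))^\theta$. By \eqref{E:loopcross},
\begin{equation}\label{E:W}
|\P(W_s>w)-\P(sX>w)|\le Ce^{-w},\qquad w>0.
\end{equation}
Condition on the loops not contained in $e^{-s}\D$ and apply \eqref{E:depth} in that disc. Divide by $Z(T)$ and let $T\to\infty$, using \eqref{E:slow} and the domination \eqref{E:dom} with some $\beta<1$. We get
\begin{equation}\label{E:renewal}
(1-e^{-c\sqrt s})\,\E\big[\Phi((W_s-\sqrt s)_+)\big]\le\Phi(s)\le\E[\Phi(W_s)].
\end{equation}
The event $E_s$ that a cluster meets levels $1$ and $s$ depends only on the loops we conditioned on. The same argument therefore gives $1=\Phi(1)\le\E[\Phi(W_s)\one_{E_s}]$.

Let $\beta_0=\inf\{\beta\ge0:\Phi(s)=O(s^\beta)\}$. By \eqref{E:dom}, $\beta_0\le1-\theta$. If $\Phi(s)=O(s^\beta)$ with $\beta<1/2$, then Cauchy--Schwarz gives $1\le Cs^\beta Z(s)^{1/2}$. Hence $\beta_0\ge(1-\theta)/2\ge\theta/2$.

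\textbf{Step 2: the error is of lower order.}
Fix $\beta\in(\beta_0-\theta/2,\beta_0)$ and put $\beta_1=\beta+\theta/2\in(\beta_0,1)$, so that $\Phi(w)\le C(1+w)^{\beta_1}$. From the density of $X$,
\[
\P(w\le sX\le w+\sqrt s)\le Cs^{-\theta/2}(1+w/s)^{-2}.
\]
Integrate this bound and \eqref{E:W} against $\d\Phi(w)$. Then \eqref{E:renewal} yields
\[
|\Phi(s)-\E[\Phi(sX)]|\le C+Cs^{\beta_1-\theta/2}\le Cs^\beta,\qquad s>1.
\]
Let $\widetilde\Phi=\Phi\one_{(1,\infty)}$ and $R(s)=\widetilde\Phi(s)-\E[\widetilde\Phi(sX)]$. For $s\le1$ we have $|R(s)|\le C\E[(sX)^{\beta_1}]$. Thus $|R(s)|\le Cs^\beta$ for all $s>0$.

\textbf{Step 3: conclusion.}
The function
\[
\alpha\in(-\theta,1)\mapsto\E[X^\alpha]=\Gamma(\theta+\alpha)\Gamma(1-\alpha)/\Gamma(\theta)
\]
is strictly convex and equals $1$ at $\alpha=0$ and $\alpha=1-\theta$. So $\E[X^\beta]<1$. With $X_i$ i.i.d.\ copies of $X$, the limit
\[
F(s):=\lim_{n\to\infty}\E[\widetilde\Phi(sX_1\cdots X_n)]=\widetilde\Phi(s)-\sum_{n\ge0}\E[R(sX_1\cdots X_n)]
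\]
exists. It satisfies $F\ge0$, $|F-\widetilde\Phi|\le Cs^\beta$ and $F(s)=\E[F(sX)]$. By Deny's theorem \cite{Den60}, a nonnegative locally bounded solution of this convolution equation is a mixture of the powers $s^\alpha$ with $\E[X^\alpha]=1$. Hence $F(s)=a+b_\theta s^{1-\theta}$. Letting $s\to0$ gives $a=0$. Finally $b_\theta>0$, since otherwise $\Phi(s)=O(s^\beta)$ with $\beta<\beta_0$.
\end{proof}

\section{The isomorphism: proof of Theorem \ref{T:iso}}\label{S:iso}

The case $\theta=1/2$ follows from Theorem \ref{T:JLQ}, so let $\theta<1/2$. We first state two lemmas and deduce the theorem from them. Fix $f$ and put
\[
p=\frac1{1-\theta},\qquad a_\theta=\Gamma(\theta)b_\theta,\qquad t=|\log\eps|,\qquad\Lambda=K\log t,
\]
where $K\ge3$ is a constant to be chosen. Around $x$ we consider the three discs $B_i=B_i(x)=D(x,e^{i\Lambda}\eps)$, $i=0,1,2$.

The \emph{local picture} $\omega_x$ consists of the \emph{inner loops}, i.e.\ those contained in $B_2$, and of the unordered family of all crossings from $\overline{B_1}$ to $\partial B_2$. It contains everything that the soup draws in $B_1$. Let $\Cc_*$ be the union of all the crossings and of the clusters of inner loops that meet a crossing. The \emph{local clusters} are $\Cc_*$ and the remaining clusters of inner loops.

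Let $\Sc$ be the event that there is a circuit in $B_1\setminus\overline{D(x,2\eps)}$. Then $\P(\Sc^c)\le t^{-cK}$. On $\Sc$, every connected set going from $D(x,2\eps)$ to $\partial B_1$ meets the circuit. So local clusters and true clusters have the same traces on $D(x,2\eps)$, and at most one cluster meeting this disc leaves $B_1$. Given the loops, $h_{\theta,\eps}(x)\one_\Sc$ thus has the law of
\[
\bar h:=\one_\Sc\,|B_0|^{-1}\sum_j\sigma_j\mu_j(B_0),
\]
where the sum is over local clusters and the signs are i.i.d.\ and symmetric.

Let $\bar L$ be $2\pi$ times the average over $B_0$ of the sum of the centred occupation field of the inner loops and the occupation measure of the crossings. Up to a deterministic additive constant, $\bar L$ is $2\pi$ times the average of $\wick L$ over $B_0$.

For $\ell\ge0$, let $\Q_\ell$ be the following law on local pictures. The inner loops form a soup in $B_2$. Independently, there is a Poisson$(\ell/\Lambda)$ number of i.i.d.\ Brownian crossings, started uniformly on $\partial B_1$. The terms $n=1$ of \eqref{E:decomp} show that $\Q_\ell$ is absolutely continuous with respect to the law of $\omega_x$. So $\bar h$ is also defined under $\Q_\ell$, by the same limits in probability.

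\begin{lemma}\label{L:decouple}
Let $x_1,x_2$ lie in a fixed compact subset of $D$, with $|x_1-x_2|\ge e^{-\sqrt t}$. Let $\mathbf G$ be the symmetric matrix with $\mathbf G_{12}=g_D(x_1,x_2)$ and $\mathbf G_{ii}=t-2\Lambda+\log\mathrm{CR}(x_i,D)$, where $\mathrm{CR}$ is the conformal radius. Let $(\ell_1,\ell_2)$ have Laplace transform $\det(I+\mathbf G\,\mathrm{diag}(\lambda_1,\lambda_2))^{-\theta}$. For $t$ large, the law of $(\omega_{x_1},\omega_{x_2})$ is within total variation distance $Ct^{2-K}$ of $\E[\Q_{\ell_1}\otimes\Q_{\ell_2}]$.
\end{lemma}

\begin{lemma}\label{L:LLN}
As $t\to\infty$, uniformly in $\ell\ge0$,
\[
\Q_\ell\Big[\big||\bar h/a_\theta|^p-\ell\big|+|\bar L-\ell|\Big]\le o(1)(\ell+t).
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{T:iso}]
We prove the theorem with $c_\theta=2\pi a_\theta^p$. Let $\xi_x=|h_{\theta,\eps}(x)/a_\theta|^p-\bar L(\omega_x)$. The disc averages of $\wick L$, tested against $f$, converge to $(\wick L,f)$ in $L^2$. It therefore suffices to show that $\int f(x)(\xi_x-\E\xi_x)\d x\to0$ in $L^1$.

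By Theorem \ref{T:JLQ}, $\|\xi_x\|_{2/p}\le Ct^2$, and $2/p>1$. Let $\xi_x'=\xi_x\one_\Sc\one_{\{|\xi_x|\le t^{K'}\}}$. By H\"older's inequality we can fix $K'$, and then $K\ge2K'+3$, such that $\E|\xi_x-\xi'_x|\to0$ uniformly on the support of $f$. It remains to prove that the variance of $\int f\xi'$ tends to $0$.

Pairs with $|x_1-x_2|<e^{-\sqrt t}$ contribute $O(t^{2K'}e^{-2\sqrt t})$ to this variance. Consider any other pair. When $\Sc$ occurs at both points, at most one cluster meets both $B_0(x_1)$ and $B_0(x_2)$. Also, $|h_{\theta,\eps}(x_i)|$ is unchanged when all signs are flipped. Hence, given the loops, $\xi'_{x_1}$ and $\xi'_{x_2}$ are independent, with laws determined by the respective local pictures. Setting $\phi(\ell)=\Q_\ell[\xi']$, Lemma \ref{L:decouple} gives
\[
\mathrm{Cov}(\xi'_{x_1},\xi'_{x_2})=\mathrm{Cov}(\phi(\ell_1),\phi(\ell_2))+O(1/t).
\]

The pair $(\ell_1,\ell_2)$ is the occupation field of a loop soup on two vertices with Green matrix $\mathbf G$. Each $\ell_i/\mathbf G_{ii}$ is Gamma$(\theta)$, and the orthonormal Laguerre polynomials $P_n$ satisfy \cite[(4.6)]{LJ11}
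\[
\E\big[P_n(\ell_1/\mathbf G_{11})P_m(\ell_2/\mathbf G_{22})\big]=\one_{\{n=m\}}\Big(\frac{\mathbf G_{12}^2}{\mathbf G_{11}\mathbf G_{22}}\Big)^n.
\]
By Lemma \ref{L:LLN}, $\|\phi(\ell_i)\|_2=o(t)$. Expanding $\phi$ in these polynomials, we obtain
\[
|\mathrm{Cov}(\phi(\ell_1),\phi(\ell_2))|\le\frac{\mathbf G_{12}^2}{\mathbf G_{11}\mathbf G_{22}}\|\phi(\ell_1)\|_2\|\phi(\ell_2)\|_2=o(1)\,g_D(x_1,x_2)^2.
\]
Since $g_D^2$ is integrable, \eqref{E:iso} follows.

The two lemmas also show that $|h_{\theta,\eps}(x)/a_\theta|^p/t$ converges in law to $\Gamma_\theta$. By symmetry of $h_\theta$ this gives the second assertion. The tail of the limit is $\exp(-(c+o(1))u^p)$, which is not Gaussian when $p<2$.
\end{proof}

\subsection{Proof of Lemma \ref{L:decouple}}

The two families of inner loops are independent of each other and of the crossings, so only the crossings need attention. Apply \eqref{E:decomp} with $A=\overline{B_1(x_1)}\cup\overline{B_1(x_2)}$ and $A'$ the complement of $B_2(x_1)\cup B_2(x_2)$.

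Let $\mathbf A=(\mathbf G+\Lambda I)^{-1}$ and $q=I-\Lambda\mathbf A$. The function $\sum_k\mathbf A_{jk}\,g_D(\cdot,x_k)$ is harmonic in $D\setminus A$ and vanishes on $\partial D$. It equals $\delta_{ij}+O(\eps^{1/2})$ on $\partial B_1(x_i)$, and $q_{ij}+O(\eps^{1/2})$ on $\partial B_2(x_i)$. By the maximum principle, Brownian motion started on $\partial B_2(x_i)$ enters $A$ through $\partial B_1(x_j)$ with probability $q_{ij}+O(\eps^{1/2})$.

For $t$ large, the entries of $q$ are at least $c/t^2$ and its eigenvalues lie in $(0,1-1/t)$. Hence
\[
|\mathfrak h(w,z)/q_{ij}-1|\le\eta:=C\Lambda e^{-\Lambda},\qquad w\in\partial B_2(x_i),\ z\in\partial B_1(x_j).
\]
Replacing $\mathfrak h$ by $q$ in \eqref{E:decomp} changes the intensity measure, in total variation, by at most
\[
\theta\sum_{n\ge1}\frac{\mathrm{tr}(q^n)}n\big((1+\eta)^n-1\big)\le C\eta t\le Ct^{2-K}.
\]
The same bound then holds for the laws of the two Poisson processes.

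After the replacement, given the numbers $N_1,N_2$ of crossings at $x_1$ and $x_2$, the crossings are independent and start uniformly. With $S=\mathrm{diag}(s_1,s_2)$ and using $(I-q)^{-1}q=\mathbf G/\Lambda$,
\[
\E[s_1^{N_1}s_2^{N_2}]=\exp\Big(\theta\sum_{n\ge1}\frac{\mathrm{tr}((qS)^n)-\mathrm{tr}(q^n)}n\Big)=\det\big(I+\Lambda^{-1}\mathbf G(I-S)\big)^{-\theta}.
\]
This is the generating function of conditionally independent Poisson variables with means $\ell_1/\Lambda$ and $\ell_2/\Lambda$.\qed

\subsection{Proof of Lemma \ref{L:LLN}}

Rescale so that $B_2=\D$. By \eqref{E:slow}, this does not change $\bar h$. The average of $g_\D(\cdot,y)$ over $\partial B_1$ equals $\Lambda$ for $y\in B_1$. So one crossing contributes to $\bar L$ a variable with mean $\Lambda$ and second moment $O(\Lambda^2)$. The inner loops contribute a centred variable with variance $O(\Lambda^2)$. Thus $\bar L$ has mean $\ell$ and variance $O(\Lambda^2+\ell\Lambda)$, which deals with the second term.

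For $r>0$, define
\[
I_r=\frac1{Z_r^2|B_0|^2}\int_{B_0\times B_0}\one_{\{\text{some local cluster meets }D(y,r)\text{ and }D(y',r)\}}\,\d y\,\d y'.
\]
Finitely many given clusters have disjoint $r$-neighbourhoods once $r$ is small. Averaging over the signs and applying Fatou's lemma, we get $\Q_\ell[\bar h^2]\le\limsup_{r\to0}\Q_\ell[I_r]$. We will show that, uniformly in $\ell\ge\sqrt t$,
\begin{equation}\label{E:moments}
\limsup_{r\to0}\Q_\ell[I_r]\le(1+o(1))(a_\theta\ell^{1-\theta})^2,\qquad\Q_\ell|\bar h|\ge(1-o(1))a_\theta\ell^{1-\theta}.
\end{equation}
These bounds imply that $|\bar h|/(a_\theta\ell^{1-\theta})\to1$ in $L^2$. As $p\le2$, the lemma follows for $\ell\ge\sqrt t$. Since $\Q_\ell[I_r]$ is nondecreasing in $\ell$, they also give $\Q_\ell|\bar h|^p\le C\sqrt t$ for $\ell\le\sqrt t$, which covers the remaining case.

\textbf{Second moment.}
Fix $y\ne y'$ in $B_0$ and let $\delta=\log(2/|y-y'|)\ge2\Lambda$. The discs $D(y,e^{-\delta})$ and $D(y',e^{-\delta})$ are disjoint. The crossings, together with the inner loops contained in neither disc, form a Poisson process of paths. Let $W$ and $W'$ be its depths in the two discs. Given these paths, the soups in the two discs are independent. By \eqref{E:depth}, the event in $I_r$ has conditional probability at most $Z(W,T)Z(W',T)$, where $T=|\log r|-\delta$.

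By optional stopping for $g_\D(\cdot,y)$ and by \eqref{E:loopcross}, the intensity of paths reaching depth $w\ge1$ in a given one of the two discs is
\begin{equation}\label{E:one}
\frac\ell{w+\delta+O(1)}+O(\delta/w).
\end{equation}
For $w,w'\ge C\delta$, the intensity of paths reaching depth $w$ in the first disc and depth $w'$ in the second is at most
\begin{equation}\label{E:two}
C\delta(\ell+\delta)/(ww').
\end{equation}
Indeed, Brownian motion started on $\partial D(y,e^{-\delta-w})$ hits $D(y',e^{-\delta-w'})$ before $\partial\D$ with probability at most $C\delta/w'$, and symmetrically. For crossings, use the strong Markov property. For loops, \eqref{E:decomp} gives the bound $\sum_{n\ge1}(C\delta^2/(ww'))^n$.

From \eqref{E:one} and \eqref{E:two}, for all $w,w'>0$,
\begin{equation}\label{E:tails}
\Q_\ell(W>w,W'>w')\le C\Big(1\wedge\frac{\ell+\delta}w\Big)\Big(1\wedge\frac{\ell+\delta}{w'}\Big).
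\end{equation}
They also show that $(W,W')/\ell$ converges in law to $(1/\mathbf e,1/\mathbf e')$ as $\delta/\ell\to0$, where $\mathbf e,\mathbf e'$ are independent standard exponential variables.

Pairs with $|y-y'|\le\sqrt r$ contribute $O(r/Z_r^2)$ to $I_r$, for fixed $t$. For the other pairs, $Z(T)/Z_r$ is at most a power of $\delta$: indeed $Z(T)\le C\delta^CZ(T+\delta)$ for $T\ge2$, by gluing with a circuit between levels $T-1$ and $T$ and a loop meeting levels $T-1$ and $T+\delta$. With \eqref{E:dom}, \eqref{E:slow} and \eqref{E:tails}, dominated convergence gives
\[
\limsup_{r\to0}\Q_\ell[I_r]\le\frac1{|B_0|^2}\int_{B_0\times B_0}\Q_\ell[\Phi(W)\Phi(W')]\,\d y\,\d y'.
\]
For uniform $y,y'$, the variable $\delta-2\Lambda$ has a fixed law with exponential tails, and $\Lambda/\ell\to0$. By \eqref{E:tails} and Proposition \ref{P:Phi}, the variables $\Phi(W)\Phi(W')/\ell^{2(1-\theta)}$ are uniformly integrable. They converge in law to $b_\theta^2(\mathbf e\mathbf e')^{\theta-1}$. Since $\E[\mathbf e^{\theta-1}]=\Gamma(\theta)$, this proves the first half of \eqref{E:moments}.

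\textbf{First moment.}
Let $J_r$ be $Z_r^{-1}$ times the proportion of $B_0$ within distance $r$ of $\Cc_*$, so that $J_r^2\le I_r$. For $y\in B_0$, let $W''$ be the depth of the crossings in $D(y,1/2)$. As in \eqref{E:one}, $W''/\ell$ converges in law to $1/\mathbf e$, uniformly in $y$. Apply the lower bound in \eqref{E:depth}, with $b=\sqrt\ell$, to the loops contained in $D(y,1/2)$. Fatou's lemma and Proposition \ref{P:Phi} give
\[
\liminf_{r\to0}\Q_\ell[J_r]\ge(1-o(1))a_\theta\ell^{1-\theta}.
\]
By Cauchy--Schwarz and the second moment bound, the same holds for $J_r\one_\Sc$. As $r\to0$, this variable is bounded in $L^2$ and converges in probability to $\one_\Sc\,\mu_{\Cc_*}(B_0)/|B_0|$. By Jensen's inequality over the other signs, the mean of this limit is at most $\Q_\ell|\bar h|$. This completes the proof of \eqref{E:moments}.\qed

\section{Loss of boundary conditions for an observed free field}\label{S:GFF}

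In this section we work in $\D$, with $g=g_\D$ and $\gamma=1/2$. Let $\lambda(\d x)=(1-|x|^2)^{-2}\d x$, which is M\"obius invariant. For any harmonic function $H$ on $\D$, possibly unbounded, let $\P^H$ be the law of $h=H+h^0$, where $h^0$ is a GFF with covariance $g$. Define the chaos measures
\[
M^\pm(\d x)=\wick{e^{\pm\gamma h(x)}}\lambda(\d x):=e^{\pm\gamma H(x)}\wick{e^{\pm\gamma h^0(x)}}\lambda(\d x),\qquad M=\tfrac12(M^++M^-).
\]
Given $h$, let $\mathbf Y$ be a Poisson process on $\D\times[0,\infty)$ with intensity $M\otimes\mathrm{Leb}$. It determines $M$ and carries no further information on $h$.

\begin{proposition}\label{P:forget}
To each smooth probability density $f$ with compact support in $\D$ one can associate a measurable function $\mathbf m_f(\mathbf Y)\in[0,\infty]$, not depending on $H$, with the following properties.
\begin{enumerate}
\item For every harmonic $H$, $|\E^H[(h,f)\mid M]|\le\mathbf m_f(\mathbf Y)$, $\P^H$-a.s.
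\item If $H_n\to0$ locally uniformly and the $f_n$ are supported in a fixed compact subset of $\D$, then $\E^{H_n}[\mathbf m_{f_n}(\mathbf Y)\wedge1]\to0$.
\end{enumerate}
\end{proposition}

We will observe finitely many points of $\mathbf Y$ at a time. The advantage is that the conditional law of $h$ is then a ferromagnet.

\subsection{Finite observations and correlation inequalities}

Let $\psi=\tau\one_{r\D}$ with $\tau>0$ and $r<1$. Let $Y_\psi$ be the set of $y$ such that $(y,u)\in\mathbf Y$ for some $u<\psi(y)$. For a finite set $Y\subset r\D$, consider the measure
\begin{equation}\label{E:posterior}
2^{-|Y|}\prod_{y\in Y}\wick{e^{\gamma\varsigma_yh(y)}}\;e^{-M(\psi)}\,\P^H(\d h)
\end{equation}
on pairs $(h,\varsigma)$ with $\varsigma\in\{\pm1\}^Y$. It is defined by Girsanov's theorem: the product shifts $h$ by $\gamma\sum_y\varsigma_yg(y,\cdot)$ and contributes the weight
\[
\exp\Big(\gamma\sum_y\varsigma_yH(y)+\gamma^2\sum_{\{y,y'\}}\varsigma_y\varsigma_{y'}g(y,y')\Big).
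\]
Let $\langle\cdot\rangle=\langle\cdot\rangle^H_{\psi,Y}$ be the normalised version of \eqref{E:posterior}. By Bayes' formula, its $h$-marginal is the law of $h$ given $Y_\psi=Y$ under $\P^H$.

For $x\in r\D\setminus Y$, set
\[
\ee^\pm(x)=\langle\wick{e^{\pm\gamma h(x)}}\rangle,\qquad\cc=\tfrac12(\ee^++\ee^-),\qquad\sh=\tfrac12(\ee^+-\ee^-),\qquad\mm(x)=\langle h(x)\rangle .
\]
Here $\ee^\pm$ is defined by one more Girsanov shift and is the density of $\langle M^\pm\rangle$ with respect to $\lambda$. We add the indices $H,\psi,Y$ when needed. Under $\P^H$, the Papangelou intensity of $Y_\psi$ with respect to $\lambda$ is $\psi(x)\cc^H_{\psi,Y}(x)$. Gaussian integration by parts gives
\begin{equation}\label{E:IBP}
\mm(x)=H(x)+\gamma\sum_{y\in Y}\langle\varsigma_y\rangle g(x,y)-\gamma\int g(x,y)\sh(y)\psi(y)\lambda(\d y),\qquad\langle\varsigma_y\rangle=\frac{\sh_{Y\setminus y}(y)}{\cc_{Y\setminus y}(y)}.
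\end{equation}
The letter $a$ will denote a constant boundary condition $H\equiv a\ge0$.

\begin{lemma}\label{L:corr}
The following inequalities hold on $r\D\setminus Y$.
\begin{enumerate}
\item $\mm^a\ge0$ and $\sh^a\ge0$. Both $\mm^a$ and $\cc^a$ are nondecreasing in $a$ and in $Y$.
\item $\cc^a-\cc^0\le\sh^a$.
\item For each harmonic $H$ there is $a_0=a_0(H,r)$ such that $|\mm^H|\le\mm^a$ and $\cc^H\le\cc^a$ for all $a\ge a_0$ and all $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi\in C_c^\infty(\D)$ equal $1$ near $r\overline\D$, and let $j=-\Delta(\chi H)/2\pi$. The restriction of $h$ to $r\D$ has the same law under $\P^H$ as under $\P^0$ tilted by $e^{(h,j)}$. Choose a smooth radial $j_1\ge0$, compactly supported in $\D\setminus r\overline\D$ and positive on the support of $j$. Its potential $\int g(\cdot,y)j_1(y)\d y$ is constant on $r\D$, and we normalise this constant to be $1$. The boundary condition $a$ then corresponds to the external field $aj_1$, and $|j|\le aj_1$ for $a$ large.

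Replace $h^0$ by the discrete GFF $\phi$ on $\frac1N\Z^2\cap\D$, and the points of $Y$ by nearest vertices. After summing over $\varsigma$, the measure \eqref{E:posterior} takes the form
\[
\exp\Big(J\sum_{u\sim v}\phi_u\phi_v+\sum_uj_u\phi_u\Big)\prod_u\nu_u(\d\phi_u),
\]
with $J>0$ and all $\nu_u$ even. Adding a point $y$ to $Y$ multiplies the density by a multiple of $\cosh(\gamma\phi_y)$. The functions $\phi_u$, $\sinh(\gamma\phi_u)$ and $\cosh(\gamma\phi_u)$ are power series with nonnegative coefficients. So (1) follows from the two Griffiths inequalities. Item (3) is Ginibre's comparison $|\langle F\rangle_j|\le\langle F\rangle_{j'}$ for such series $F$ and for $|j|\le j'$. See \cite{Gin70} and \cite[Chapter VIII]{Sim74}. By the FKG inequality, $\ee^-$ is nonincreasing in $a$. Hence $\cc^a-\sh^a=\ee^{-,a}\le\ee^{-,0}=\cc^0$, which is (2).

It remains to let $N\to\infty$. After the Girsanov shifts, all quantities are ratios of expectations of $e^{-M(\psi)}$ and $(h,f)e^{-M(\psi)}$, where $M^\pm$ is multiplied by a function with integrable singularities $|\cdot-y|^{-\gamma^2}$. These expectations converge, because in the $L^2$ phase the discrete chaos measures converge in law jointly with the field.
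\end{proof}

For $f\ge0$ supported in $r\D$, set $\mm^\infty_\psi(f)=\sup_a(\mm^a_{\psi,Y_\psi},f)$. This is a function of $Y_\psi$ alone. On average it decreases when we observe more, whatever the true boundary condition is:

\begin{lemma}\label{L:super}
If $\psi\le\psi'$, then $\E^H[\mm^\infty_{\psi'}(f)\mid Y_\psi]\le\mm^\infty_\psi(f)$ for every harmonic $H$.
\end{lemma}

\begin{proof}
Given $Y_\psi=Y$, the process $Y'=Y_{\psi'}\setminus Y$ has Papangelou intensity $(\psi'-\psi)\cc^H_{\psi',Y\cup Y'}$. For $a$ large, Lemma \ref{L:corr} gives $\cc^H_{\psi',Y\cup Y'}\le\cc^a_{\psi',Y\cup Y''}$ whenever $Y'\subset Y''$. By the Holley--Preston criterion \cite[Theorem 1.1]{GK97}, this implies that the conditional law of $Y'$ under $\P^H$ is stochastically dominated by the one under $\P^a$. As $\mm^a$ is nondecreasing in the set of points,
\[
\E^H[(\mm^a_{\psi',Y_{\psi'}},f)\mid Y_\psi=Y]\le\E^a[(\mm^a_{\psi',Y_{\psi'}},f)\mid Y_\psi=Y]=(\mm^a_{\psi,Y},f),
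\]
where the equality is the tower property. Let $a\uparrow\infty$.
\end{proof}

The main estimate, proved in the next subsection, is:

\begin{lemma}\label{L:main}
For all $r_0<1$ and $\eta>0$, there is $\psi=\tau\one_{r\D}$ with $r>r_0$ such that $\E^0[\mm^\infty_\psi(f)]\le\eta$ for all probability densities $f$ supported in $r_0\D$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{P:forget}]
Let $\psi_k=k\one_{(1-1/k)\D}$ and $\mathbf m_f=\liminf_k\mm^\infty_{\psi_k}(f)$. Under $\P^H$, the martingale $(\mm^H_{\psi_k,Y_{\psi_k}},f)$ converges a.s.\ to $\E^H[(h,f)\mid M]$. So Lemma \ref{L:corr}(3) gives the first item.

Take $\psi$ from Lemma \ref{L:main}. By Lemma \ref{L:super} and Fatou's lemma, $\E^H[\mathbf m_f\mid Y_\psi]\le\mm^\infty_\psi(f)$. Therefore $\E^H[\mathbf m_f\wedge1]\le\E^H[\mm^\infty_\psi(f)\wedge1]$. If $H_n\to0$ locally uniformly, the Cameron--Martin norm of $\chi H_n$ tends to $0$. So the law of $Y_\psi$ under $\P^{H_n}$ converges in total variation to its law under $\P^0$. The limit superior in the second item is thus at most $\eta$, which is arbitrary.
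\end{proof}

\subsection{Proof of Lemma \ref{L:main}}

Fix $\psi=\tau\one_{r\D}$ and $a\ge0$. We sample $Y=Y_\psi$ under $\P^0$, but compute $\langle\cdot\rangle$ with the boundary condition $a$. On $r\D$, define the radial functions
\[
u=\E^0[\mm^a],\qquad v=\E^0[\cc^a],\qquad k=\E^0\big[\sh^a(1-\cc^0/\cc^a)\big].
\]
By monotone convergence, it suffices to choose $\tau$ and $r$ such that $u\le\eta$ on $r_0\D$ for all $a$. No constant below depends on $a$ or $r$.

\textbf{Step 1: $u$ is subharmonic.}
Since $\mm^a\ge0$, \eqref{E:IBP} shows that $\E^0[\sh^a]$ is integrable on $r\D$. Since $\E^0[\cc^0]=1$, Lemma \ref{L:corr} shows that $v\ge1$ and that $v$ is integrable too. Take expectations in \eqref{E:IBP}, and compute the sum over $Y$ using the Papangelou intensity $\tau\cc^0$. This gives
\begin{equation}\label{E:u}
u(x)=a-\gamma\tau\int_{r\D}g(x,y)k(y)\lambda(\d y).
\end{equation}
By Lemma \ref{L:corr}(2) and Cauchy--Schwarz, $k\ge\E^0[(\cc^a-\cc^0)^2/\cc^a]\ge(v-1)^2/v$. In particular, $u$ is subharmonic, $0\le u\le a$, and
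\begin{equation}\label{E:vk}
v\le2+k,\qquad v\le1+\sqrt k+k.
\end{equation}

\textbf{Step 2: a bound on $u$ in terms of $v$.}
For $\rho\in(0,1)$, let $B=B(z,\rho)=\{y:g(z,y)>\log(1/\rho)\}$, a hyperbolic disc centred at $z$. Assume that $B\subset r\D$. Put $\varphi=\gamma^2g_B(z,\cdot)$ and
\[
K_\rho v(z)=\int_Be^{\varphi}v\,\d\lambda .
\]
The kernel $K_\rho$ is symmetric. Its total mass $A_\rho$ is finite and does not depend on $z$, and $A_\rho\le C\rho^2$ for $\rho\le1/2$. We claim that
\begin{equation}\label{E:Jensen}
\log\cosh(\gamma u(z))\le\log v(z)+\log(1/\rho)+\tau K_\rho v(z).
\end{equation}

Write $h=h^B+h_B$, where $h^B$ is a zero-boundary GFF in $B$ and $h_B$ is harmonic in $B$. The variance of $h_B(z)$ is $\log(1/\rho)$. The factor $\wick{e^{\pm\gamma h^B(z)}}$ shifts $h$ by $\pm\varphi/\gamma$ and leaves $h_B$ unchanged. Hence
\[
\ee^\pm(z)=\rho^{\gamma^2/2}\Big\langle\exp\Big(\pm\gamma h_B(z)\pm\sum_y\varsigma_y\varphi(y)-\frac\tau2M^+(e^{\pm\varphi}-1)-\frac\tau2M^-(e^{\mp\varphi}-1)\Big)\Big\rangle .
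\]
Subtracting from \eqref{E:IBP} its harmonic extension from $\partial B$ gives
\[
\gamma\mm(z)=\gamma\langle h_B(z)\rangle+\sum_y\langle\varsigma_y\rangle\varphi(y)-\tau\int\varphi\,\sh\,\d\lambda .
\]
Now apply Jensen's inequality and the bound $e^{\pm\varphi}-1\mp\varphi\le e^\varphi\one_B$. We get $\log\ee^\pm\ge\log\rho\pm\gamma\mm-\tau K_\rho\cc$ at $z$, and so $\log\cc\ge\log\rho+\log\cosh(\gamma\mm)-\tau K_\rho\cc$. Taking $\E^0$ proves \eqref{E:Jensen}, because $\log$ is concave and $\log\cosh$ is convex.

\textbf{Step 3: a bound uniform in $a$.}
We show, in the manner of Keller and Osserman \cite{Kel57,Oss57}, that
\begin{equation}\label{E:KO}
u(z_0)\le C_\tau\qquad\text{whenever }\overline{B(z_0,1/2)}\subset r\D.
\end{equation}
We only use \eqref{E:vk}, \eqref{E:Jensen} and the identity $\Delta u\,\d x=2\pi\gamma\tau k\,\d\lambda$. These are M\"obius invariant, so we may take $z_0=0$.

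Let $d(z)=(1/4-|z|^2)_+$. Since $|\Delta(d^4)|\le Cd^2$, testing $\Delta u$ against $d^4$ and using \eqref{E:vk} gives
\[
\tau\int d^4v\le C\tau+C\int d^2u .
\]
Next use \eqref{E:Jensen} with $\rho=\alpha d(z)$, where $\alpha$ is so small that $d$ is comparable to $d(z)$ on $B(z,\rho)$. Bound $\gamma u\le\log2+\log\cosh(\gamma u)$ and $\log v\le\tau\rho^2v-\log(\tau\rho^2)$. Integrating against $d^2$ yields
\[
\int d^2u\le C_{\alpha,\tau}+C\alpha^2\tau\int d^4v .
\]
The constants $C$ in the last two displays are absolute, and $\int d^2u$ is finite. Choosing $\alpha$ small, we deduce that $\int d^2u\le C_\tau$. Subharmonicity then gives \eqref{E:KO}.

\textbf{Step 4: conclusion.}
The bound \eqref{E:KO} holds for $|z_0|\le r'$, where $r'\to1$ as $r\to1$. By \eqref{E:u},
\[
\gamma\tau\int_{r'\D}\log\frac{r'}{|y|}\,k(y)\lambda(\d y)=u(r')-u(0)\le C_\tau .
\]
Let $w(y)=1-|y|$. It follows that for any fixed compact subset of $\D$, the integral of $wk\,\d\lambda$ over this set is at most $C'_\tau$ once $r$ is close enough to $1$. The constant $C'_\tau$ does not depend on the set.

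Fix $r_1\in(r_0,1)$. Let $\nu$ be the restriction of $w\lambda$ to $\{r_0<|z|<r_1\}$, divided by its total mass $N(r_1)$. The measure $w\lambda$ is infinite, so $N(r_1)\to\infty$ as $r_1\to1$. On $B(z,\rho)$, $w$ is comparable to $w(z)$ with constants depending only on $\rho$. Hence, for $r$ close to $1$,
\[
\int(k+K_\rho k)\,\d\nu\le C_{\rho,\tau}/N(r_1).
\]
Integrate \eqref{E:Jensen} against $\nu$. Use \eqref{E:vk}, and the fact that the radial subharmonic function $u$ is nondecreasing in $|z|$. Letting $r\to1$ and then $r_1\to1$, we obtain
\[
\limsup_{r\to1}\ \sup_{a\ge0}\ \log\cosh(\gamma u(r_0))\le\log(1/\rho)+2\tau A_\rho .
\]
Choose $\rho$ close to $1$, then $\tau$ small, and finally $r$ close to $1$.\qed

\section{Measurability: proof of Theorems \ref{T:clusters} and \ref{T:level}}\label{S:meas}

\subsection{The critical intensity}\label{SS:critical}

Let $\theta=1/2$, let $h$ be the GFF of Theorem \ref{T:JLQ}, and let $\Mc=\wick{\cosh(\gamma h)}\,\d x$. We first record a local form of a folklore fact; compare \cite[Section 9]{JLQ23}.

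\begin{lemma}\label{L:Wick}
The restriction $\Mc|_V$ is measurable with respect to $\wick{h^2}|_V$.
\end{lemma}

\begin{proof}
Let $Q_\eps$ be a mollification of $\wick{h^2}$ at scale $\eps$. By Wick's formula, $Q_\eps(x)^n$ is a finite sum of integrals of $\wick{h(y_1)\cdots h(y_{2k})}$, $k\le n$, over points $y_i$ within distance $\eps$ of $x$. The weights are deterministic, with total mass $O(|\log\eps|^n)$, and the mass is $1$ for $k=n$. After integration against a test function, replacing every $y_i$ by $x$ produces an error $O(\eps^c)$ in $L^2$. So
\[
\wick{h^{2n}}=\lim_{\eps\to0}\Big(Q_\eps^n-\sum_{k<n}a_{k,\eps}\wick{h^{2k}}\Big)
\]
for some deterministic functions $a_{k,\eps}$. By induction, all even Wick powers in $V$ are measurable with respect to $\wick{h^2}|_V$. Finally $\Mc=\sum_n\gamma^{2n}\wick{h^{2n}}/(2n)!$ in $L^2$.
\end{proof}

We now show that $V^*$ is measurable with respect to $\Mc|_V$. As in \cite{SS13}, we compare two conditionally independent samples. Let $(\Lc,\sigma)$ and $(\Lc',\sigma')$ be two signed soups which are conditionally i.i.d.\ given $\Mc|_V$. Let $h,h'$ be their fields and $V^*,V'^*$ their sets \eqref{E:Vstar}. It suffices to prove that $V'^*\subset V^*$ a.s., since symmetry then gives equality.

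Fix an open disc $b$ with rational centre $x$ and rational radius, such that $\overline b\subset V$. Let $f$ be a smooth probability density with $\{f>0\}=b$. Let $\tilde f\ge0$ be smooth with compact support in $D\setminus\overline V$. Let $E'=\{\overline b\subset V'^*\}$. We claim that
\begin{equation}\label{E:zero}
\E\big[(h,f)(h,\tilde f)\one_{E'}\big]=0.
\end{equation}

Consider first a deterministic polygon $U$ with $\overline b\subset U\subset V$. Let $h^U$ and $h'^U$ be the zero-boundary parts of the two fields in $U$. Map $U$ conformally onto $\D$, sending $x$ to $0$. Let $H,H'$ be the images of the harmonic parts, and let $f_U$ be the density of the image of $f\,\d x$. The measure $M$ of Section \ref{S:GFF} is the image of $\Mc|_U$ times a deterministic positive function, so it is the same for both fields. Sample $\mathbf Y$ from $M$, independently of everything else.

Given $h-h^U$, the image of $h|_U$ has law $\P^H$, and knowing $\Mc|_V$ amounts to knowing $M$. By conditional independence of the two samples and Proposition \ref{P:forget}(1),
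\begin{equation}\label{E:XU}
X_U:=\E\big[(h,f)\mid h-h^U,\Lc',\sigma'\big]=\E\big[(h,f)\mid h-h^U,\Mc|_V\big]\quad\text{satisfies}\quad|X_U|\le\mathbf m_{f_U}(\mathbf Y).
\end{equation}
This holds a.s.\ for all polygons $U$ at once. The upper bound does not involve $H$, so we may estimate it using the second sample.

On $E'$, let $O$ be the component of $V'^*$ containing $b$. Let $U_n$ be the component containing $x$ of the interior of the union of the closed dyadic squares of side $2^{-n}$ contained in $O$. For $n$ large it is a polygon, and $U_n\uparrow O$. The events $E'_n=E'\cap\{\overline b\subset U_n\}$ increase to $E'$.

By the Markov property and Theorem \ref{T:JLQ}, given $O$, the field $h'|_O$ is a zero-boundary GFF in $O$. So on $\{U_n=U\}$, given $O$ and $H'$, the process $\mathbf Y$ has the law it has under $\P^{H'}$. As $n\to\infty$, the uniformising maps of $U_n$ converge locally uniformly to that of $O$, and $g_{U_n}\uparrow g_O$. Therefore, given $O$, the supports of the $f_{U_n}$ stay in a compact subset of $\D$, and $H'\to0$ locally uniformly in probability. Proposition \ref{P:forget}(2) and \eqref{E:XU} show that $X_{U_n}\one_{E'_n}\to0$ in probability.

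The events $E'_n\cap\{U_n=U\}$ are measurable with respect to $\Lc'$, and $(h,\tilde f)$ is measurable with respect to $h-h^U$. Summing over $U$,
\[
\E[X_{U_n}^2\one_{E_n'}]\le\E[(h,f)^2]\qquad\text{and}\qquad\E\big[(h,f)(h,\tilde f)\one_{E'_n}\big]=\E\big[X_{U_n}(h,\tilde f)\one_{E'_n}\big].
\]
A sequence which is bounded in $L^2$ and tends to $0$ in probability tends to $0$ weakly in $L^2$. This proves \eqref{E:zero}.

By Lemma \ref{L:Wick}, $\Mc|_V$ is a function of $\Lc$. So the signs $\sigma$ remain i.i.d.\ and symmetric given $(\Lc,\Lc')$. Hence \eqref{E:zero} says that $\sum_\Cc\mu_\Cc(f)\mu_\Cc(\tilde f)=0$ a.s.\ on $E'$, where the sum is over the clusters of $\Lc$. Since $\mu_\Cc$ has support $\overline\Cc$ and $\tilde f$ is arbitrary, on $E'$ no cluster of $\Lc$ meets both $b$ and $D\setminus\overline V$. Almost surely, every loop not contained in $V$ meets $D\setminus\overline V$. Thus $b\subset V^*$ on $E'$. Taking the union over $b$ gives $V'^*\subset V^*$.

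Together with Lemma \ref{L:Wick}, this proves the first assertion of Theorem \ref{T:clusters} for $\theta=1/2$.

\subsection{Subcritical intensities}

\begin{proof}[Proof of Theorem \ref{T:clusters}]
Let $\theta<1/2$ and $\Lc=\Lc_D^\theta$. Let $\widehat\Lc$ be an independent soup in $D$ with intensity $1/2-\theta$ and centred occupation field $\wick{\widehat L}$. Then $\Lc\cup\widehat\Lc$ is a critical soup with occupation field $\wick L+\wick{\widehat L}$. For a closed disc $b\subset V$, set
\[
\Pi=\P\big(b\subset V^*(\Lc\cup\widehat\Lc)\bigm|\Lc\big).
\]
By Section \ref{SS:critical}, the indicator of this event is a.s.\ a fixed measurable function of $(\wick L+\wick{\widehat L})|_V$. Integrating over $\widehat\Lc$ shows that $\Pi$ is measurable with respect to $\wick L|_V$. We claim that
\begin{equation}\label{E:sprinkle}
\{\Pi>0\}=\{b\subset V^*(\Lc)\}\qquad\text{a.s.}
\end{equation}
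Applied to all rational discs, this gives the first assertion of the theorem.

Adding loops can only shrink $V^*$, which gives one inclusion. For the other, condition on the clusters of $\Lc$ not contained in $V$, and suppose that $b$ lies in a component $O$ of $V^*(\Lc)$. By the Markov property, the loops of $\Lc\cup\widehat\Lc$ contained in $O$ form a \emph{critical} soup in $O$. Its closed clusters are locally finite and do not touch $\partial O$. So there is a compact set $K\subset O$ whose interior contains $b$ and all those closed clusters that meet $b$.

Now condition further on $\Lc$ and on the loops of $\widehat\Lc$ contained in $O$. The loops in $D$ that meet both $K$ and $\partial O$ have finite loop measure. So with positive conditional probability, none of them belongs to $\widehat\Lc$. None of them belongs to $\Lc$ either. On this event, every cluster of $\Lc\cup\widehat\Lc$ whose closure meets $b$ stays in $K$. Hence $b\subset V^*(\Lc\cup\widehat\Lc)$, and \eqref{E:sprinkle} follows.

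Finally, let $\theta\in(0,1/2]$. For $x\in D$, let $F(x)$ be the intersection of all polygons $V$ such that $x\in V^*$. If $x$ lies in no closed cluster, then $F(x)=\{x\}$. If $x\in\overline\Cc$, then $F(x)$ is the filling of $\overline\Cc$. The boundary of this filling lies in $\overline\Cc$, so distinct clusters have distinct fillings. The closed clusters are therefore the level sets of $F$ with more than one point. They are determined by the countable family $(V^*)_V$, and hence by $\wick L$.
\end{proof}

\subsection{The field and its level lines}

\begin{proof}[Proof of Theorem \ref{T:level}]
1. By Theorem \ref{T:iso}, $\wick L|_V$ is measurable with respect to $h_\theta|_V$. Theorem \ref{T:clusters} then gives the sets $V^*$ and the closed clusters, and hence the CLE. To recover the sign of a cluster $\Cc$, choose smooth functions $0\le\chi_n\le1$ decreasing to $\one_{\overline\Cc}$, in a way that depends only on $\overline\Cc$. The closed clusters are disjoint and $\sum_{\Cc'}\mu_{\Cc'}(D)^2<\infty$. By dominated convergence,
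\[
\E\Big[\big((h_\theta,\chi_n)-\sigma_\Cc\mu_\Cc(D)\big)^2\Bigm|\Lc_D^\theta\Big]=\sum_{\Cc'\ne\Cc}\mu_{\Cc'}(\chi_n)^2\to0 .
\]
As $\mu_\Cc(D)>0$, this determines $\sigma_\Cc$.

2. Each $\mu_\Cc$ is a function of $\overline\Cc$ by Theorem \ref{T:JLQ}, and the signs are independent of the loops. So the claim follows from Theorem \ref{T:clusters}.

3. Recall the construction of \cite[Theorem 1.8]{JLQ23}. The CLE exploration is stopped while it traces the outer boundary of a cluster $\Cc_0$, and the unexplored domain $\Omega$ is sent to $\Hb$ by a conformal map $\varphi$. The field $h_\theta^{\rm mixed}$ and the curve $\eta$ are the images of $h_\theta|_\Omega$ and of the rest of that boundary. By \cite{Qia19}, this pair is independent of $(\Omega,\varphi)$. Moreover, every cluster other than $\Cc_0$ that meets $\Omega$ is a cluster of an ordinary soup in $\Omega$, so its closure is compact in $\Omega$. Consequently
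\[
\Omega\setminus\overline{\Cc_0}=\bigcup_{V:\ \overline V\subset\Omega}V^* .
\]
By the local statement in item 1, the right-hand side is a function of $(h_\theta^{\rm mixed},\Omega,\varphi)$. So is $\eta$, which bounds the component of $\varphi(\Omega\setminus\overline{\Cc_0})$ adjacent to $\R^+$. Since $(\Omega,\varphi)$ is independent of $(h_\theta^{\rm mixed},\eta)$, Fubini's theorem shows that $\eta$ is a function of $h_\theta^{\rm mixed}$ alone.
\end{proof}

\end{document}
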